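\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,latexsym,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}

\begin{document}

\centerline{\Large\bf WELL CONDITIONED POLYNOMIAL SYSTEMS}
\bigskip
\centerline{\Large\bf FROM ESTIMATED TRANSVERSALITY}
\vskip 1.5cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\sc Abstract}
{\small We solve, in several variables, the problem of Shub and Smale of constructing
polynomial systems which are well conditioned at all their zeros. For a fixed number of
variables, a deterministic algorithm of quadratic cost produces a system whose condition
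number is at most a constant times the square root of the B\'ezout number. This is optimal
for comparable degrees, and optimal up to a logarithmic factor in general. A second algorithm
is polynomial in the number of coefficients and the B\'ezout number, uniformly in the number of
variables. The main idea is to read the condition number as estimated transversality along the
contact distribution of the sphere.}
\vskip 1cm

\section{Introduction.}

M. Shub and S. Smale showed in \cite{SS1} that the cost of solving polynomial equations by
continuation is governed by a condition number. In \cite{SS2} they proved that most systems are
well conditioned at all their zeros. Such systems are the natural starting points of a
homotopy, and in \cite{SS3} they asked for an explicit one, given by a formula or by a
polynomial time algorithm. They singled out the case of one variable, where no example was
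known either. That case was solved by Beltr\'an, Etayo, Marzo and Ortega-Cerd\`a in
\cite{BEMO}, with the optimal order of growth, and refined in \cite{Et21,BL22}.

Those constructions prescribe the zeros. In several variables the zeros of a system cannot be
chosen freely, and to our knowledge the problem has remained open there. The usual starting
system $z_i^{d_i}-z_0^{d_i}$ has a condition number which is exponential in the degree. For
this reason B\"urgisser and Cucker \cite{BC11} use a symbolic method instead of continuation
when the degree exceeds the number of variables. Lairez's solution of Smale's 17th problem
\cite{La17} avoids the question by extracting a random starting system from the input.

Let $\cH_d$ be the space of homogeneous polynomials of degree $d$ in $z_0,\ldots,z_n$. It
carries the Weyl norm $\|\cdot\|$, for which the monomials
$p_\alpha=\binom{d}{\alpha}^{1/2}z^\alpha$ are orthonormal. For a unit vector
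$x\in\C^{n+1}$ and $h\in\cH_d$ we write
$$\nabla h(x)=d^{-1/2}\,h'(x)|_{x^\perp}.$$
\begin{definition}
Let $f=(f_1,\ldots,f_n)$, with $f_i\in\cH_{d_i}$ and $\|f\|^2=\sum\|f_i\|^2$. Its condition
number is
$$\mu(f)=\|f\|\,\max\{\|\nabla f(x)^{-1}\|:\ |x|=1,\ f(x)=0\},$$
with $\mu(f)=\infty$ if some zero is degenerate.
\end{definition}
We order the degrees as $1\le d_1\le\cdots\le d_n=D$. We denote by $\cB=d_1\cdots d_n$ the
B\'ezout number and by $N=\sum\binom{n+d_i}{n}$ the number of coefficients. Algorithms run in
the real number model, with arithmetic operations, comparisons and square roots at unit cost.
Our main result is
\begin{theorem}\label{main}
For every $n$ there are a constant $C_n$ and a deterministic algorithm which, given
$d_1,\ldots,d_n$, returns after at most $C_nN^2$ operations a system $f$ of these degrees with
$$\mu(f)\le C_n\sqrt{\cB}.$$
\end{theorem}
For a random system the estimate of \cite{SS2} is $O(n\sqrt N\,\cB^{1/4})$. If all the degrees
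equal $d$, this is of order $d^{3n/4}$, whereas Theorem \ref{main} gives $d^{n/2}$. The latter
order cannot be improved:
\begin{theorem}\label{lower}
There is $c_n>0$ such that every system satisfies
$$\mu(f)\ge c_n\sqrt{\cB}\,\big(\log(2D/d_1)\big)^{-n/2}.$$
\end{theorem}
The constant $C_n$ given by our proof grows very quickly with $n$. A different way of choosing
the perturbations solves the problem uniformly in the number of variables.
\begin{theorem}\label{uniform}
There are an absolute constant $C$ and a deterministic algorithm which, given $n$ and
$d_1,\ldots,d_n$, returns after at most $(N\cB)^C$ operations a system $f$ of these degrees with
$\mu(f)\le(N\cB)^C$.
\end{theorem}
Thus both the cost and the condition number are polynomial in the size of a system and of its
set of zeros. We will see that they are also bounded by $N^{O(\log\log N)}$, and by a power of
$N$ when $\max(n,D)\ge\min(n,D)^{1+\epsilon}$ for a fixed $\epsilon>0$. We do not obtain a
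b ound polynomial in $N$ alone for all $n$ and $D$.

The method comes from contact geometry. Homogeneous polynomials are CR functions on the sphere
$S^{2n+1}$, and $\nabla$ is the derivative along the contact distribution in the metric rescaled
by the degree. So $\|f\|/\mu(f)$ measures the transversality of $f$ to zero in the sense of
Ibort, Mart\'{\i}nez-Torres and Presas \cite{IMP,Pr02}. To construct contact pencils, Presas
\cite{Pr02} follows Donaldson \cite{Do96,Do99} and achieves such transversality by adding peak
functions, one well separated family at a time. The number of families does not depend on the
degree. We observe that each choice in this scheme is a search of bounded size, so that the
scheme is an algorithm. To reach $\sqrt{\cB}$ we run it at a different scale for each equation,
and place peaks only near the zero set of the previous equations.

Treating one equation at a time is an idea of Auroux \cite{Au97}. When the degrees are equal and
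large, the mere existence of systems as in Theorem \ref{main} follows from the holomorphic
version of the Donaldson--Auroux theorem, stated by Mohsen in \cite{Mo22}. That version has
recently been applied to point configurations on Riemann surfaces by Hedenmalm and Xie
\cite{HX26}.

Section \ref{prelim} contains the definitions and the transversality statements. In Section
\ref{proof} we deduce Theorem \ref{main} from them, and in Section \ref{trans} we prove the one
which is new. In Section \ref{paths} we use the one-parameter result of \cite{Pr02} to join our
systems by well conditioned paths. Theorems \ref{lower} and \ref{uniform} are proved in Sections
\ref{optimal} and \ref{many}.

\section{Definitions and results.}\label{prelim}
Up to the end of Section \ref{optimal} the number $n$ is fixed. A constant is called uniform if
it depends only on $n$, and on the transversality constant $\eta$ when one is given. The letters
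$c,C$ denote positive uniform constants which may change from line to line.

\subsection{Basic concepts.}
Points of $\CP^n$ are represented by vectors of the unit sphere $S\subset\C^{n+1}$, and
$\|h\|_\infty$ is the maximum of $|h|$ on $S$. The peak function at $y\in S$ is
$\sigma_y(z)=\langle z,y\rangle^d$. It satisfies $\langle h,\sigma_y\rangle=h(y)$ for
$h\in\cH_d$. The Weyl norm is unitarily invariant, so for orthonormal $x,v$ the functionals
$h\mapsto h(x)$ and $h\mapsto\nabla h(x)v$ are orthonormal. Recall also that
$\|h\|_\infty\le\|h\|\le\binom{n+d}{n}^{1/2}\|h\|_\infty$.

We use on $\CP^n$ the rescaled distance
$$\rho_d(x,y)=\sqrt{d\,(1-|\langle x,y\rangle|^2)},$$
with closed balls $B_d(y,R)$. The peak functions have Gaussian decay:
$$|\sigma_y(x)|\le\exp(-\rho_d(x,y)^2/2).$$
The normalized volume of $B_d(y,R)$ is $\min(1,R^2/d)^n$. Hence, for $r\le1$, an $r$-separated
set has at most $(1+2R/r)^{2n}$ points in a ball of radius $R$. It follows that if a family
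$\Lambda$ has at most $M$ members in each ball of radius $1$, then
\begin{equation}\label{sum}
\sum_{y\in\Lambda}\exp(-\rho_d(x,y)^2/4)\le CM\qquad\text{for all }x.
\end{equation}

\subsection{Local expressions.}
Let $f=(f_1,\ldots,f_i)$, with $f_j\in\cH_{d_j}$, and let $y\in S$. The local expression of $f$
at $y$ and at scale $d$ is the map $F^y:y^\perp\to\C^i$ given by
$$F^y_j(v)=\sqrt{d/d_j}\;f_j\big(y+v/\sqrt d\big).$$
The vector $v$ represents the point $x=z/|z|$, where $z=y+v/\sqrt d$. We have
$\rho_d(x,y)\le|v|$, and for $r\le1/2$ every point of $B_d(y,r)$ is represented by some
$|v|\le2r$. Let $P:y^\perp\to x^\perp$ be the orthogonal projection, whose singular values lie in
$[1/|z|,1]$. Homogeneity and Euler's identity give
\begin{eqnarray}
F^y_j(v)&=&\sqrt{d/d_j}\;|z|^{d_j}f_j(x),\qquad 1\le|z|^{d_j}\le\exp(d_j|v|^2/2d),\label{val}\\
(F^y_j)'(v)u&=&|z|^{d_j-1}\big(\nabla f_j(x)Pu+\sqrt{d_j}\,\langle u,x\rangle f_j(x)\big).\label{der}
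\end{eqnarray}

For a linear map $A$ with values in $\C^i$ put $\nu(A)=\min_{|u|=1}|A^*u|$, with $\nu=\infty$ if
$i=0$. This is a $1$-Lipschitz function of $A$, equal to $\|A^{-1}\|^{-1}$ when $A$ is
invertible. For a holomorphic map $G$ we set
$$\tau(G,v)=\max\{|G(v)|,\ \nu(G'(v))\}.$$
\begin{definition}
Let $d\ge\max d_j$. We say that $f$ is $\eta$-transverse at scale $d$ if $\tau(F^y,0)\ge\eta$
for every $y\in S$.
\end{definition}
Since $(F^y)'(0)=\nabla f(y)$, this implies $\nu(\nabla f)\ge\eta$ at the zeros of $f$. The
property is preserved when $d$ increases.
\begin{lemma}\label{chart}
Suppose that $d_j\le d$ for all $j$.
\begin{enumerate}
\item If $\|f_j\|_\infty\le1$ for all $j$, then the first and second derivatives of $F^y$ are
uniformly bounded on $\{|v|\le1\}$.
\item If $|v|\le1$ and $v$ represents $x$, then $\tau(F^y,v)\le4\,\tau(F^x,0)$.
\end{enumerate}
\end{lemma}
\noindent{\bf Proof:}
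The function $g(v)=f_j(y+v/\sqrt{d_j})$ is bounded by $\exp(|v|^2/2)$, and
$F^y_j(v)=\lambda^{-1}g(\lambda v)$ with $\lambda=\sqrt{d_j/d}\le1$. The first claim follows from
Cauchy's estimates. For the second, note that $|\langle u,x\rangle|\le|u|/\sqrt d$. Then
(\ref{val}) and (\ref{der}) give $|F^y(v)|\le2|F^x(0)|$ and
$\nu((F^y)'(v))\le2\nu(\nabla f(x))+2|F^x(0)|$. \hfill$\Box$

\subsection{Transversality results.}
We quote the holomorphic case of the local theorem of \cite{Pr02}. It extends results of
\cite{Do96,Au97,Do99}.
\begin{theorem}[Proposition 5.1 of \cite{Pr02}]\label{local}
Given $l\ge m\ge1$ there is an integer $p$ with the following property. Let $G_s$, $s\in[0,1]$,
be a smooth family of holomorphic maps from the unit ball of $\C^l$ to $\C^m$, with $|G_s|\le1$,
and let $0<\delta<1/4$. Then there is a smooth curve $w:[0,1]\to\C^m$, with $|w|<\delta$, such
that
$$\tau(G_s+w(s),v)\ge\delta(\log\delta^{-1})^{-p}\qquad\text{for }|v|<1/2,\ s\in[0,1].$$
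\end{theorem}
The next statement, which adds one equation to a transverse system, is proved in Section
\ref{trans}.
\begin{theorem}\label{extend}
Let $0\le i<n$ and $0<\eta\le1$. Let $f=(f_1,\ldots,f_i)$ be $\eta$-transverse at scale $d$, with
$\|f_j\|_\infty\le1$ for all $j$. Then one can compute, with at most $Cd^{2n}$ operations, a
polynomial $h\in\cH_d$ such that
\begin{enumerate}
\item $\|h\|_\infty\le1$ and $\|h\|^2\le C\,d_1\cdots d_i\,d^{\,n-i}$,
\item $(f,h)$ is $\eta'$-transverse at scale $d$, for a uniform $\eta'>0$.
\end{enumerate}
\end{theorem}

\section{Proof of the main result.}\label{proof}
Start with the empty system, which is $1$-transverse at every scale. Suppose that
$(f_1,\ldots,f_i)$ has been constructed, has components bounded by $1$ on $S$, and is
$\eta_i$-transverse at scale $d_i$, where $\eta_i\le1$ depends only on $n$. It is then
$\eta_i$-transverse at scale $d_{i+1}$, and Theorem \ref{extend} provides $f_{i+1}$ and
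$\eta_{i+1}$. Because the degrees are increasing,
$$\|f_{i+1}\|^2\le C\,d_1\cdots d_i\,d_{i+1}^{\,n-i}\le C\cB.$$
After $n$ steps we have $\|f\|\le C\sqrt{\cB}$, and $\|\nabla f(x)^{-1}\|\le\eta_n^{-1}$ at every
zero. Therefore $\mu(f)\le C\sqrt{\cB}$. The cost is $O(D^{2n})$, and $D^n\le n!\,N$. This proves
Theorem \ref{main}. \hfill$\Box$

\section{Transversality results.}\label{trans}
In this section we prove Theorem \ref{extend}. Distances and local expressions are taken at scale
$d$. The local expression of $h\in\cH_d$ at $y$ is denoted by $H^y$. Note that the local
expression of $\sigma_y$ at $y$ is the constant $1$. The algorithm uses finitely many uniform
constants, which can be taken rational.

\subsection{The globalization scheme.}
Let $X\subset\CP^n$ be the zero set of $f$. It is smooth, of dimension $n-i$ and of degree
$d_1\cdots d_i$.

Suppose that $|F^y(0)|<\eta$, so that $\nu((F^y)'(0))\ge\eta$. Let $\pi$ be the orthogonal
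projection onto $\ker(F^y)'(0)\cong\C^{n-i}$. By Lemma \ref{chart} and the inverse function
theorem, there is a uniform $a\in(0,\eta)$ such that the map
$$v\mapsto(s,t)=\big(F^y(v)-F^y(0),\ \pi v\big)$$
has a holomorphic inverse $\phi_y$ on $\{|s|<2a,\ |t|<2a\}$. This inverse satisfies $\phi_y(0)=0$
and $|\phi_y|<1$, and $\phi_y'$, $(\phi_y')^{-1}$, $\phi_y''$ are uniformly bounded.

We call $y$ active if $|F^y(0)|<a$. Fix a uniform $r\le1/4$ so small that
\begin{itemize}
\item if $y$ is active, the ball $\{|v|\le2r\}$ lies in $\phi_y(\{|s|<a,\ |t|<a\})$;
\item if $y$ is not active, $|F^y|\ge a/2$ on this ball.
\end{itemize}
For active $y$ define
$$T_y(h)=\min_{|v|\le2r}\tau\big((F^y,H^y),v\big).$$
By (\ref{val}) and Cauchy's estimates,
\begin{equation}\label{open}
|T_y(h)-T_y(\tilde h)|\le C\max_{B_d(y,1)}|h-\tilde h|.
\end{equation}
The local step, proved in Subsection \ref{pert}, is the following.
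\begin{proposition}\label{step}
There are uniform constants $c_0\le1$ and $p$ with the following property. If $y$ is active,
$\|h\|_\infty\le1$ and $0<\delta<1/4$, there is $w\in\C$, $|w|\le\delta$, with
$$T_y(h+w\sigma_y)\ge c_0\,\delta(\log\delta^{-1})^{-p}.$$
It can be computed with a number of operations, and of evaluations of $f$, $h$ and their
derivatives, which depends only on $n$, $\eta$ and $\delta$.
\end{proposition}

Choose an $r/2$-separated set such that the balls of radius $r$ around its points cover $\CP^n$.
It is obtained greedily from an $r/2$-dense set of $O(d^n)$ points, for instance from fine grids
in the standard affine charts. Let $\Lambda$ be the set of its active points. Given $R\ge2$, a
greedy colouring splits $\Lambda$ into $R$-separated families $\Lambda_1,\ldots,\Lambda_J$, some
of them possibly empty, with $J=\lceil CR^{2n}\rceil$.

By (\ref{sum}) and (\ref{open}) there is a uniform $K\ge2$, independent of $R$, with the following
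properties. Any sum $\psi=\sum w_{y'}\sigma_{y'}$ over a subset of $\Lambda$, with
$|w_{y'}|\le\delta$, has $\|\psi\|_\infty\le K\delta$. Adding $\psi$ to $h$ changes each $T_y(h)$
by at most $K\delta$. If all the $y'$ are at distance at least $R$ from $y$, the change is at most
$K\delta\exp(-R^2/16)$.

Now follow the scheme of \cite[Proposition 4.2]{Pr02}. Define
$$\delta_1=\frac1{4K},\qquad\beta_j=c_0\,\delta_j(\log\delta_j^{-1})^{-p},\qquad
\delta_{j+1}=\frac{\beta_j}{8K}.$$
The numbers $\ell_j=\log\delta_j^{-1}$ satisfy $\ell_{j+1}\le\ell_j+C\sqrt{\ell_j}$. Hence
$\ell_j\le Cj^2\le CR^{4n}$ for $j\le J$. We can therefore fix a uniform $R$ such that
\begin{equation}\label{key}
K\delta_j\exp(-R^2/16)\le\beta_j/4\qquad\text{for }j=1,\ldots,J.
\end{equation}
Put $h_0=0$. At stage $j$ apply Proposition \ref{step} to $h_{j-1}$ and $\delta_j$ at each
$y\in\Lambda_j$, and set
$$h_j=h_{j-1}+\sum_{y\in\Lambda_j}w_y\sigma_y.$$
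This is allowed, because $\|h_j\|_\infty\le K\sum\delta_l\le1$ at all stages. Let $h=h_J$.

Take $y\in\Lambda_j$. By (\ref{key}), the other points of $\Lambda_j$ lower $T_y$ by at most
$\beta_j/4$. The later stages lower it by at most $K\sum_{l>j}\delta_l\le\beta_j/4$. So
$T_y(h)\ge\beta_J/2$ for all $y\in\Lambda$. Near the inactive points of the net we have
$|F^y|\ge a/2$. By Lemma \ref{chart}, the system $(f,h)$ is $\eta'$-transverse at scale $d$ with
$\eta'=\min(a,\beta_J)/8$, which is uniform.

It remains to bound the Weyl norm. By the reproducing property,
$$\|h\|^2=\sum_{y\in\Lambda}\overline{w_y}\,h(y)\le\#\Lambda.$$
For $y\in\Lambda$, the points $\phi_y(-F^y(0),t)$ with $|t|<2a$ represent a piece of
$X\cap B_d(y,1)$. This piece is a graph over a ball of uniform radius, so its Fubini--Study volume
is at least $c\,d^{-(n-i)}$. The balls $B_d(y,1)$ have bounded overlap, and by Wirtinger's theorem
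the volume of $X$ is a fixed multiple of its degree. Hence
$\#\Lambda\le C\,d_1\cdots d_i\,d^{\,n-i}$.

The net and its colouring cost $O(d^{2n})$ operations. Each of the $O(d^n)$ points then requires a
bounded number of evaluations and one update of the coefficients, at a cost $O(d^n)$ each. This
proves Theorem \ref{extend}. \hfill$\Box$

\subsection{The local perturbation.}\label{pert}
We prove Proposition \ref{step}. Put $s_0=-F^y(0)$ and $G(s,t)=H^y(\phi_y(s,t))$. By (\ref{val})
we have $|G|\le2$. Apply Theorem \ref{local}, with $\delta/2$, to the constant family
$t\mapsto G(s_0,2at)/2$. It gives $w$ with $|w|\le\delta$ and
$$\max\{|G(s_0,t)+w|,\ |\partial_tG(s_0,t)|\}\ge\beta\qquad\text{for }|t|<a,$$
where $\beta=c\,\delta(\log\delta^{-1})^{-p}\le1$.

Let $|v|\le2r$ and write $v=\phi_y(s,t)$, so that $F^y(v)=s-s_0$. The first two derivatives of $G$
are uniformly bounded. Hence one of the following holds:
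$$|F^y(v)|\ge c\beta,\qquad|H^y(v)+w|\ge\beta/2,\qquad|\partial_tG(s,t)|\ge\beta/2.$$
In the coordinates $(s,t)$ the derivative of $(F^y,H^y)$ is
$$\left(\begin{array}{cc}I&0\\ \partial_sG&\partial_tG\end{array}\right).$$
In the third case it has a right inverse of norm at most $C/\beta$. So in all cases
$\tau((F^y,H^y+w),v)\ge\beta'$, where $\beta'=c\beta$.

By Lemma \ref{chart}, $\tau((F^y,H^y+w),v)$ is a uniformly Lipschitz function of $(v,w)$. Take
finite $c\beta'$-dense subsets of $\{|v|\le2r\}$ and of $\{|w|\le\delta\}$, with $c$ small. Accept
a value $w$ of the second set if $\tau\ge3\beta'/4$ at all the points of the first. Some value is
accepted, and every accepted value satisfies $T_y(h+w\sigma_y)\ge\beta'/2$. Each test has bounded
cost, since $\nu(A)\ge b$ means that $AA^*-b^2I$ is positive semidefinite. \hfill$\Box$

\section{Paths of systems.}\label{paths}
So far Theorem \ref{local} has been used only for constant families. With the parameter it gives
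a version of Auroux's isotopy theorem \cite{Au97} with control of the speed, in the spirit of
\cite{Pr02}. It applies in particular to the systems of Section \ref{proof} when the degrees are
equal.
\begin{proposition}
Let $f^0,f^1\in(\cH_d)^n$ be $\eta$-transverse at scale $d$, with components bounded by $1$ on
$S$. Then they are joined by a piecewise smooth path $f^s$, $s\in[0,1]$, with
$$\mu(f^s)\le C\sqrt{\cB},\qquad\|\partial_sf^s\|_\infty\le C.$$
\end{proposition}
\noindent{\bf Proof:}
We repeat the globalization with $i=0$, so that all points are active. Replace $h$ by a path of
systems, starting from $(1-s)f^0+sf^1$. Replace the numbers $w_y$ by curves
$w_y:[0,1]\to\C^n$, and $T_y$ by its minimum over $s$. The local step is now Theorem \ref{local}
with $l=m=n$, applied after division by a uniform constant. Take $\delta_1$ so small that the
total perturbation is at most $c\eta$ in the sup norm. The two ends of the perturbed path are then
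joined to $f^0$ and $f^1$ by $\eta/2$-transverse segments. The resulting path is uniformly
transverse and uniformly bounded on $S$. Since $\|f^s\|\le Cd^{n/2}\|f^s\|_\infty$, the bound on
$\mu$ follows.

Suppose that the speed of the path is uniformly bounded before stage $j$. The families of local
expressions then form a totally bounded set for the $C^1$ norm in $v$ on
$[0,1]\times\{|v|\le2r\}$. A curve $w$ which works for one family works for the nearby ones, with
half of the margin. So all the $w_y$ of this stage can be taken from a finite list of smooth curves
independent of $d$. By (\ref{sum}) the speed is uniformly bounded after stage $j$. The margins do
not depend on the speed, so neither does the choice of $R$. \hfill$\Box$

\section{Optimality of the bound.}\label{optimal}
In this section we prove Theorem \ref{lower}. The idea is that each group of nearby zeros forces
$f_n$ to carry a definite amount of Weyl norm, and that most groups are small.
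\begin{lemma}\label{bessel}
Let $l\ge d$, let $h\in\cH_l$, and let $\Lambda$ be $1/2$-separated for $\rho_d$. Then
$$\sum_{y\in\Lambda}\max_{B_d(y,5)}|h|^2\le C\|h\|^2.$$
\end{lemma}
\noindent{\bf Proof:}
Let $x_y$ be a point where the maximum on $B_d(y,5)$ is attained. Since $\rho_l\ge\rho_d$, each
$\rho_l$-ball of radius $1$ contains at most $C$ members of the family $(x_y)$. By (\ref{sum}),
the Gram matrix of the peak functions $\sigma_{x_y}\in\cH_l$ has absolute row sums at most $C$,
hence norm at most $C$. Therefore $\sum|\langle h,\sigma_{x_y}\rangle|^2\le C\|h\|^2$.
\hfill$\Box$

\begin{lemma}\label{count}
Let $G$ be a holomorphic map from $\{|v|\le4\}\subset\C^n$ to $\C^n$, with $|G|\le A$ and $A\ge2$.
Then $G$ has at most $C(\log A)^n$ zeros in $\{|v|\le1\}$ at which $\nu(G')\ge1$.
\end{lemma}
\noindent{\bf Proof:}
We have $|G''|\le CA$ on $\{|v|\le2\}$. So there is $t=c/A$ such that, for each of these zeros
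$v_0$, we have $|G(v)|\ge|v-v_0|/2$ whenever $|v-v_0|\le2t$. The balls of radius $t$ around these
zeros are thus disjoint. The Taylor polynomial of degree $l$ of $G$ differs from $G$ by at most
$2^{-l}A$ on $\{|v|\le2\}$, and this is less than $t/2$ for some $l\le C\log A$. By Rouch\'e's
theorem this polynomial map has an isolated zero in each ball. By B\'ezout's theorem it has at most
$l^n$ isolated zeros. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{lower}:}
Normalize $\|f\|=1$, and put $\mu=\mu(f)$ and $\lambda=D/d_1$. We may assume that
$\mu^2\le\cB$. Then $f$ has exactly $\cB$ zeros. By (\ref{der}), at any scale $d$ the map
$G=2\mu F^y$ satisfies $\nu(G')\ge1$ at its zeros in $\{|v|\le1\}$. So Lemma \ref{count} bounds the
number of zeros of $f$ in $B_d(y,1/2)$.

We work first at scale $d_1$. Let $\Lambda$ be a maximal $1/2$-separated set, and let $A_y$ be the
maximum of $\mu|f|$ on $B_{d_1}(y,5)$. Lemma \ref{bessel} gives $\sum A_y^2\le C\mu^2\le C\cB$. By
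(\ref{val}), $|G|\le2A_y\exp(8\lambda)$ on $\{|v|\le4\}$. If $A_y\ge T\ge1$, the number of zeros in
$B_{d_1}(y,1/2)$ is therefore at most
$$C(\lambda+\log A_y)^n\le C\lambda^nA_y^2/T.$$
Take $T=C\lambda^n$ with $C$ large. Then the balls with $A_y\ge T$ contain at most $\cB/2$ zeros
altogether. Call the remaining zeros good. If $x$ is good, then $\mu|f|\le T$ on $B_{d_1}(x,4)$,
and hence on $B_D(x,4)$.

Now we work at scale $D$. Let $\Lambda'$ be a maximal $1/2$-separated set of good zeros. For
$y\in\Lambda'$, formula (\ref{val}) gives $|G|\le C\sqrt\lambda\,T$ on $\{|v|\le4\}$. So
$B_D(y,1/2)$ contains at most $C(\log2\lambda)^n$ zeros. On the other hand
$|\nabla f_n(y)|\ge1/\mu$, so by Cauchy's estimate $|f_n|\ge c/\mu$ somewhere in $B_D(y,1)$.
Lemma \ref{bessel} gives $\#\Lambda'\le C\mu^2$. We conclude that
$\cB/2\le C\mu^2(\log2\lambda)^n$. \hfill$\Box$

\section{The case of many variables.}\label{many}
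From now on all constants, including those implied by $O(\cdot)$, are absolute. We still obtain
transversality by adding smaller and smaller perturbations. These are now spread over the whole
sphere, and they are chosen so as to control a potential. Walks guided by a potential are familiar
in discrepancy theory, see \cite{BS13}.

\subsection{Avoiding a set of real codimension two.}
Let $V$ be a complex vector space, and let $\cG$ be a finite family of vectors of $V$ which is
invariant under change of sign. Averages over $\cG$ are denoted by $E$. Let $2\le m\le L$. Let
$\Omega$ be a disjoint union of at most $L$ cubes $[-1,1]^{2r-2}$, where the integer $r\in[2,m]$
depends on the cube. For each $q\in\Omega$ let $J_q:V\to\C^r$ be a linear map. We assume that, for
$u\in\C^r$, $\gamma\in\cG$ and $q,q'$ in the same cube,
\begin{eqnarray}
&&E\,({\rm Re}\langle J_q\gamma,u\rangle)^2=|u|^2,\label{iso}\\
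&&|J_q\gamma|\le L,\qquad|J_q\gamma-J_{q'}\gamma|\le L|q-q'|.\label{lip}
\end{eqnarray}
\begin{proposition}\label{walk}
With $L^{O(m)}\#\cG$ operations and evaluations of vectors $J_q\gamma$, one can find
$\varphi=\sum c_\gamma\gamma$ such that $\sum|c_\gamma|\le L^{O(1)}$ and
$|J_q\varphi|\ge L^{-O(m)}$ for all $q\in\Omega$.
\end{proposition}
\noindent{\bf Proof:}
For $\zeta\in\C^r$ and $s>0$ put $p=m+r-1$ and
$$U(\zeta,s)=s^{m-1/2}(s+|\zeta|^2)^{-p},\qquad\Phi(\varphi,s)=\int_\Omega U(J_q\varphi,s)\,dq.$$
Let $\Delta$ be the Laplacian in $\zeta$, and write $b=s/(s+|\zeta|^2)$. A direct computation gives
\begin{eqnarray*}
\frac sU\,(\Delta U-4m\,\partial_sU)&=&8mp\,b-4p(p+1)\,b^2-4m^2+2m\\
&\le&2m-\frac{4m^2}{m+r}\ \le\ 0.
\end{eqnarray*}
Consider the function
$$\theta\mapsto U\big(\zeta+\theta\sqrt s\,J_q\gamma,\ (1-2m\theta^2)s\big).$$
It equals $U(\zeta,s)(1-2m\theta^2)^{m-1/2}(1+b_1\theta+b_2\theta^2)^{-p}$, with $|b_1|\le L$ and
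$|b_2|\le2L^2$. So it extends holomorphically to $|\theta|\le1/(4L^2)$, where it is bounded by
$8U(\zeta,s)$. Its Taylor remainder after order two is therefore $O(L^6\theta^3)\,U(\zeta,s)$. When
we average over $\cG$, the linear term vanishes. By (\ref{iso}), the quadratic term becomes
$\frac12\theta^2s(\Delta U-4m\,\partial_sU)\le0$. Fixing $\theta=cL^{-6}$, with $c$ small, we
obtain
\begin{equation}\label{super}
E\,\Phi\big(\varphi+\theta\sqrt s\,\gamma,\ (1-2m\theta^2)s\big)\le(1+\theta^2/10)\,\Phi(\varphi,s).
\end{equation}

{\it The walk.} Put $\varphi_0=0$ and $s_t=(1-2m\theta^2)^t$. Given $\varphi_t$, compute
$\Phi(\varphi_t+\theta\sqrt{s_t}\,\gamma,s_{t+1})$ for every $\gamma\in\cG$, with relative error at
most $\theta^2/10$. Let $\varphi_{t+1}$ be the candidate with the least computed value. By
(\ref{super}) the potential grows at each step by a factor at most
$1+\theta^2/2\le(1-2m\theta^2)^{-1/4}$. Since $\Phi(0,1)\le4^mL$, it follows that
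\begin{equation}\label{growth}
\Phi(\varphi_t,s_t)\le L^{O(m)}s_t^{-1/4}.
\end{equation}
We also have $\theta\sum_{l\ge t}\sqrt{s_l}\le\sqrt{s_t}/\theta$. This gives the bound on
$\sum|c_\gamma|$. With $L'=L/\theta$, it also shows that $q\mapsto J_q\varphi$ is $L'$-Lipschitz
for every candidate $\varphi$, and that
\begin{equation}\label{future}
|J_q(\varphi-\varphi_t)|\le L'\sqrt{s_t}
\end{equation}
for every candidate $\varphi$ considered from time $t$ on.

Suppose that $|J_q\varphi_t|\le\sqrt{s_t}$ at some point $q$. Then $|J\varphi_t|\le2\sqrt{s_t}$ on a
subset of the same cube of measure at least $L^{-O(m)}s_t^{r-1}$. On this subset
$U\ge5^{-2m}s_t^{1/2-r}$, so
$$\Phi(\varphi_t,s_t)\ge L^{-O(m)}s_t^{-1/2}.$$
Together with (\ref{growth}), this forces $s_t\ge L^{-C_1m}$ for an absolute constant $C_1$. We stop
at the first $t$ for which $s_t<L^{-C_1m}$. This takes $L^{O(1)}$ steps, and then
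$|J_q\varphi_t|>\sqrt{s_t}\ge L^{-O(m)}$ for all $q$.

{\it The cost of one integral.} Let $\varphi$ be a candidate for $\varphi_{t+1}$ and let
$s=s_{t+1}$. The function $W(q)=(s+|J_q\varphi|^2)^{1/2}$ is $L'$-Lipschitz, and the integrand is
proportional to $W^{-2p}$. Subdivide each cube of $\Omega$ dyadically. Stop at a subcube when its
diameter is at most $c\,\theta^2(mL')^{-1}$ times the value of $W$ at its centre. For small $c$ the
midpoint rule on the resulting partition has the required accuracy. We must count the subcubes.

We claim that in a cube of dimension $2r-2$ the set $\{W\le\beta\}$ has measure at most
$L^{O(m)}\beta^{2r-2}$. This is clear if $\beta\ge1$, and the set is empty if $\beta<\sqrt s$.
Otherwise choose $l\le t$ with $\beta\le\sqrt{s_l}\le2\beta$. By (\ref{future}) we have
$|J_q\varphi_l|\le2L'\sqrt{s_l}$ on the set, so that
$U(J_q\varphi_l,s_l)\ge L^{-O(m)}s_l^{1/2-r}$ there. By (\ref{growth}) its measure is at most
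$L^{O(m)}s_l^{r-3/4}$, which proves the claim.

A subcube of side $\ell$ which is subdivided further lies in $\{W\le L^{O(1)}\ell\}$. By the claim
there are at most $L^{O(m)}$ such subcubes for each $\ell$. Since $W\ge\sqrt s\ge L^{-O(m)}$, only
$O(m\log L)$ values of $\ell$ occur. Finally, $\varphi$ is a combination of $L^{O(1)}$ members of
$\cG$. So each integral costs $L^{O(m)}$ operations and evaluations. \hfill$\Box$

\subsection{The equations of high degree.}
In this subsection the variables are $z_0,\ldots,z_k$.
\begin{proposition}\label{high}
Let $1\le k\le D$ and $l_1,\ldots,l_k\le D$. With $(2D)^{O(k)}$ operations one can find
$g\in\prod_i\cH_{l_i}$, and $h_l\in\cH_l$ for $l=1,\ldots,k$, all of Weyl norm at most $1$, with
the following property. There is $\epsilon\ge(2D)^{-O(k)}$ such that, at every zero $x$ of $g$ on
the unit sphere,
$$\nu(\nabla g(x))\ge\epsilon,\qquad|h_l(x)|\ge\epsilon\quad(l=1,\ldots,k).$$
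\end{proposition}
\noindent{\bf Proof:}
A polynomial $h\in\cH_l$ is bounded by $3\|h\|_\infty$ on the ball of radius $1+1/l$. Hence
$|h'|\le3l\|h\|_\infty$ and $|h''|=O(l^2)\|h\|_\infty$ on the unit ball.

We first construct, for each degree $l$ which occurs, a polynomial
$G_l=\sum\varepsilon_\alpha p_\alpha$ with $\varepsilon_\alpha=\pm1$ and
$\|G_l\|_\infty=O(k\log2D)$. We use the method of conditional expectations \cite{AS}. Take a
$1/(6D)$-dense subset of the sphere with $(2D)^{O(k)}$ points. Consider the real vectors
$b=({\rm Re}\,(\omega p_\alpha(x)))_\alpha$, where $x$ is in this subset and $\omega^4=1$. They
satisfy $\sum b_\alpha^2\le1$. The quantity
$$\sum_b\prod_\alpha(1+\varepsilon_\alpha b_\alpha/2)$$
is affine in each $\varepsilon_\alpha$. So, starting from $\varepsilon=0$, we can fix the signs one
by one without increasing it. Each product is at least
$\exp(\frac12\sum\varepsilon_\alpha b_\alpha-\frac14)$. This bounds $G_l$ on the subset, and the
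derivative estimate extends the bound to the sphere.

Next we twist by characters, as Bourgain does in \cite{Bo85}. Let $M$ be the power of $2$ with
$D<M\le2D$. Let $\Gamma$ be the group of matrices ${\rm diag}(1,\omega_1,\ldots,\omega_k)$ with
$\omega_j^M=1$, whose entries can be computed with square roots. Distinct monomials of degree $l$
define distinct characters of $\Gamma$. Hence, for every $h\in\cH_l$, the average of
$|\langle G_l\circ A,h\rangle|^2$ over $A\in\Gamma$ equals $\|h\|^2$.

Let $V=\prod_{i=1}^k\cH_{l_i}\times\prod_{l=1}^k\cH_l$. Let $\cG$ be the family of vectors with one
non-zero component, out of the $2k$, which equals $2\sqrt k\,\omega\,G_l\circ A$. Here $l$ is the
degree of that component, $A\in\Gamma$ and $\omega^4=1$. Then $\#\cG=(2D)^{O(k)}$, and (\ref{iso})
holds for every map $V\to\C^r$ whose components are orthonormal functionals. We use two kinds of
cubes. All free complex coordinates below range over the square $[-1,1]^2$.
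\begin{itemize}
\item For $a\ne b$, let $q=(z,w)$ with $z_a=1$, $w_a=0$ and $w_b=1$. Let $(x,v)$ be the orthonormal
pair obtained from $(z,w)$ by the Gram--Schmidt process. Put
$J_q(g,h)=(g(x),\nabla g(x)v)$. Here $r=2k$ and the dimension is $4k-2$.
\item For each $a$ and each $l\le k$, let $q=z$ with $z_a=1$, and $x=z/|z|$. Put
$J_q(g,h)=(g(x),h_l(x))$. Here $r=k+1$ and the dimension is $2k$.
\end{itemize}
Up to phases, every orthonormal pair $(x,v)$ arises in the first way. Indeed, scale $x$ by its
largest coordinate to get $z$, subtract from $v$ the multiple of $z$ which cancels $v_a$, and scale
the result by its largest coordinate. Likewise every point $x$ arises in the second way.

The distance from $w$ to the line $\C z$ is at least $1/\sqrt3$. So $x$ and $v$ are
$(2k)^{O(1)}$-Lipschitz functions of $q$, and (\ref{lip}) holds with $L=(2D)^{O(1)}$. Apply
Proposition \ref{walk} with $m=2k$. The resulting vector has Weyl norm at most $(2D)^{O(k)}$, and we
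divide it by this norm. At a zero of $g$ the component $g(x)$ of $J_q$ vanishes, so the lower bound
on $|J_q|$ gives both inequalities. \hfill$\Box$

\subsection{Proof of Theorem \ref{uniform}.}
Let $k$ be the largest integer such that at least $k$ of the degrees are $\ge k$. Then
$1\le k\le\min(n,D)$, $k^k\le\cB$, and $d_i\le k$ for $i\le n-k$. Moreover
$$N\ge\binom{n+D}{n}\ge\binom{n+D}{k}\ge\Big(\frac{n+D}{k}\Big)^k.$$
Hence $(n+D)^k\le Nk^k\le N\cB$. It is enough to bound the cost and the condition number by
$(n+D)^{O(k)}$, listing only the non-zero coefficients of the output. The same inequality also gives
$k\le\log_2N$, and from it the two bounds in terms of $N$ stated in the Introduction.

Write the variables as $z=(z_0,\ldots,z_k)$ and $y=(y_1,\ldots,y_{n-k})$. Apply Proposition
\ref{high} to the $k$ largest degrees; we may assume that $\epsilon\le1$. Put
$\vartheta=(nD)^{-1/2}$. The system $f$ consists of the polynomials
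$$f_i(z,y)=y_i^{d_i}-\vartheta^{d_i}h_{d_i}(z),\qquad i=1,\ldots,n-k,$$
followed by the components of $g(z)$. We have $\|f\|\le2\sqrt n$.

At a zero $Z=(z,y)\ne0$ we have $z\ne0$, and we normalize $|z|=1$. Then
$\vartheta^{d_i}\epsilon\le|y_i|^{d_i}\le\vartheta^{d_i}$. It follows that $|Z|^2\le1+1/D$ and
$|y_i|^{d_i-1}\ge\vartheta^k\epsilon$.

Let $u\perp Z$ and $\xi=f'(Z)u$. Since $f'(Z)Z=0$, we can add to $u$ a multiple of $Z$ and obtain a
vector $(a,b)$ with $a\perp z$, $f'(Z)(a,b)=\xi$ and $|u|\le|(a,b)|$. The last $k$ equations give
$|a|\le|\xi|/\epsilon$. The others read
$$d_i\,y_i^{d_i-1}b_i=\xi_i+\vartheta^{d_i}h_{d_i}'(z)a.$$
As $|h_{d_i}'(z)|\le3d_i$, they give $|b_i|\le4\vartheta^{-k}\epsilon^{-2}|\xi|$. Finally, at
$x=Z/|Z|$ we have $\nabla f_i(x)u=d_i^{-1/2}|Z|^{1-d_i}\xi_i$, and $|Z|^{d_i-1}\le2$. Therefore
$$\mu(f)\le C\,n\sqrt D\;\vartheta^{-k}\epsilon^{-2}\le(n+D)^{O(k)}.$$
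The cost is that of Proposition \ref{high} and of writing the $f_i$, which is also
$(n+D)^{O(k)}$. \hfill$\Box$

\end{document}
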